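\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\cp}{\mathbb{C}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pu}{\varpi^{\flat}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
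\newcommand{\gal}{\mathrm{Gal}(\overline{K}/K)}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Fl}{\mathcal{F}\ell}

\title{Twisted Jacquet modules and local-global compatibility modulo $p$ for unramified reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an unramified reductive group over $\qp$ of any Dynkin type, with $p$ larger than its Coxeter number. We study Jacquet modules of mod $p$ representations of $G(\qp)$, twisted by characters with values in a perfectoid field of characteristic $p$. Under standard hypotheses on the Hecke algebra, we prove that these modules never vanish on a Hecke eigenspace of completed cohomology. We deduce that, for a compact Shimura variety of abelian type, the representation of $G(\qp)$ on the eigenspace determines the indecomposable summands of the Galois representation at $p$. No condition is imposed on the local Galois representation.
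\end{abstract}

\tableofcontents

\section{Introduction}

A basic prediction of the $p$-adic Langlands program is that a Hecke eigenspace in completed cohomology, regarded as a representation of a $p$-adic group, remembers the Galois representation at $p$. For $\mathrm{GL}_2(\qp)$ one recovers it by Colmez's functor (\cite{Col}, \cite{Eme}). For $\mathrm{GL}_2$ over an unramified extension of $\qp$, Breuil, Herzig, Hu, Morra and Schraen \cite{BHHMS} replace Fontaine's ring by a completed localization $A$ of the Iwasawa algebra of the unipotent radical. They attach modules over $A$ to both sides and compare them. Du \cite{Du} lifts the Galois side to characteristic zero, and expects the result to be related to completed cohomology.

There are further results for general linear groups, through the Lubin--Tate tower (\cite{Sch18}, \cite{Liu}) or through Fontaine--Laffaille theory (\cite{LLMPQ}). Outside type A, the mod $p$ results known to us concern special local representations, such as generic ordinary ones for $\mathrm{GSp}_4(\qp)$ (\cite{EL}). Breuil \cite{Bre} has extended Colmez's functor to split groups. However, we know of no general reason for a functor of this kind to be nonzero on a supersingular eigenspace. This paper proves such a nonvanishing theorem for all unramified groups and derives local-global compatibility from it.

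Let $G$ be a connected reductive group over $\zp$ with Borel subgroup $B=TN$ and Lie algebra $\g$. \emph{Throughout, $p$ is odd and larger than the Coxeter number of every simple factor of $G$.} Let $E/\qp$ be a finite extension, with integers $\OO_E$, uniformizer $\varpi$ and residue field $\F$. Put $G_j=\ker(G(\zp)\to G(\mathbb{Z}/p^j))$.

Let $C$ be a complete algebraically closed nonarchimedean field over $\F$, with a pseudo-uniformizer $\pu$. Let $\chi:N(\qp)\to1+\m_C$ be a continuous character which is trivial on $[N,N](\qp)$. For a smooth $\F$-representation $\pi$ of $B(\qp)$, the \emph{twisted Jacquet module} is
\begin{equation}\label{eq:J}
J_\chi(\pi)=\varinjlim_{N'}\big(\pi\otimes_\F(\OO_C/\pu)(\chi)\big)^{N'}.
\end{equation}
Here $N'$ increases through the compact open subgroups of $N(\qp)$, and the transition maps are corestrictions. We use the \emph{generic} characters of Definition \ref{def:generic}. For $\mathrm{GL}_2$ over an unramified field these are exactly the $C$-points of $\Spa(A)$.

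\begin{defn}\label{def:arith}
Let $(\T,\m)$ be a complete Noetherian local $\OO_E$-algebra with residue field $\F$. An \emph{arithmetic module} is a nonzero compact $\T$-module $\M$ with a continuous $\T$-linear action of $G(\qp)$, such that:
\begin{enumerate}
\item[(A1)] $\M$ is finite free over $\OO_E[[G_1]]$;
\item[(A2)] on $D(G_1,E)\otimes_{\OO_E[[G_1]]}\M$, where $D(G_1,E)$ is the distribution algebra, each element of the centre of $U(\g_E)$ satisfies a monic polynomial over $\OO((\mathrm{Spf}\,\T)^{\mathrm{rig}})$;
\item[(A3)] $\dim\T/\varpi\le\dim B$.
\end{enumerate}
\end{defn}

These are the usual properties of completed homology when it is concentrated in one degree. Condition (A2) is a weak form of the relation between infinitesimal characters and Sen polynomials (\cite{DPS}). Condition (A3) is the dimension predicted by Galois deformation theory.

\begin{thm}\label{thm:A}
Let $\M$ be an arithmetic module and $\pi=(\M/\m\M)^\vee$. For every generic character $\chi$, the module $J_\chi(\pi)$ is not killed by $\m_C$.
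\end{thm}

Now let $(\mathsf G,\mathsf X)$ be a Shimura datum of abelian type with $\mathsf G_{\qp}=G_{\qp}$. Assume that its Shimura varieties are compact, of dimension $n$, and that the rational points of the centre of $\mathsf G$ are discrete in its finite adelic points. Let $K$ be the completion of the reflex field at a place above $p$, let $\mu$ be the Hodge cocharacter, and fix a neat tame level $U^p$. Let $\m$ be a maximal ideal, with residue field $\F$, of the completed spherical Hecke algebra, and let $\T$ be the localization at $\m$. Assume that
\begin{equation}\label{eq:conc}
H^i(\Sh_{U^pU_p,\overline K},\F)_\m=0\quad\text{for }i\ne n\text{ and all open }U_p\subseteq G_1.
\end{equation}
By Yang--Zhu \cite{YZ}, this holds if $\m$ is generic at one odd auxiliary unramified prime. It implies (A1) for the completed homology $\M=\varprojlim_{U_p}H_n(\Sh_{U^pU_p},\OO_E)_\m$. Put $\widetilde H=\varinjlim_{U_p}H^n(\Sh_{U^pU_p,\overline K},\F)_\m$.

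\begin{thm}\label{thm:B}
There is an additive functor $\V$ from smooth $\F$-representations of $B(\qp)$ to discrete $\F[\gal]$-modules, constructed from the local datum $(G,\mu)$, with the following property. Assume \eqref{eq:conc}, that $\M$ is an arithmetic module, and that
\[\widetilde H[\m]\cong\overline V\otimes_\F\pi\]
for a finite dimensional representation $\overline V$ of $\gal$ and a representation $\pi$ of $G(\qp)$. Then $\V(\pi)^{\oplus\dim\overline V}$ is a nonzero direct sum of copies of $\overline V$.

In particular $\pi|_{B(\qp)}$ determines the set of indecomposable direct summands of $\overline V$. It determines $\overline V$ itself if these summands are pairwise non-isomorphic.
\end{thm}

The theorem covers orthogonal and symplectic groups, and it recovers extension classes as well as Jordan--H\"older factors. Proposition \ref{prop:SO} derives its hypotheses, for $\mathrm{SO}_{2m+1}$, from the classical description of the cohomology. We note two limits. The result is modulo $p$, so it does not settle the expectation of \cite{Du} in characteristic zero. We also do not prove that the number of copies of $\overline V$ is finite, which is why multiplicities of repeated summands are not recovered.

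Let us describe the proofs. For Theorem \ref{thm:A} we need a $\chi$-eigenvector whose corestrictions do not tend to zero. We look for it on a curve in the Hecke algebra, away from the point $\m$. The curve is chosen so that the support of the specialized module meets the slice defined by $\chi$ in an isolated point. Poincar\'e duality gives a pairing between eigenvectors for $\chi$ and for $\chi^{-1}$, bounded independently of $N'$. Local duality at the isolated point shows that the pairing is nonzero on some pair of vectors. We then show that corestriction does not change its value on that pair.

For Theorem \ref{thm:B} we regard $\chi$ as a section of a bundle on the Fargues--Fontaine curve. The Igusa stack allows us to exchange a zero of this section with the untilt over which the Shimura variety is defined. The monodromy of $J_\chi(\pi)$ in that zero then becomes the Galois action on cohomology.

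Several ideas come from elsewhere. Using symbols of Casimir elements at critical radii to bound supports modulo $p$ is due to Sorgdrager \cite{Sor}, who treats forms of $\mathrm{GL}_2$. Lemma \ref{lem:h} imitates the isotropy of the global nilpotent cone (Laumon, Ginzburg \cite{Gin}). Proposition \ref{prop:flat} is the flatness argument of Gee--Newton \cite{GN}. Lemma \ref{lem:curve} is a variant of the Quillen lemma of Ardakov--Wadsley \cite{AW}. Proposition \ref{prop:orth} adapts the method of Rodier and M\oe glin--Waldspurger \cite{MW}. Section \ref{sec:legs} is an analogue at $\ell=p$ of the minuscule geometric Casselman--Shalika formula \cite{FGV}, in the spirit of the Kirillov model of Colmez--Wang \cite{CW}.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:supp} bounds supports of arithmetic modules, and Section \ref{sec:nonvan} proves Theorem \ref{thm:A}. Section \ref{sec:legs} contains the geometry, and Section \ref{sec:V} proves Theorem \ref{thm:B}.

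We write $d=\dim N$, $d'=\dim B$ and $D=d+d'=\dim G$. The Lie algebras of $B,T,N$ are $\fb,\mathfrak t,\n$, and a bar denotes the opposite. We write $\g=\bigoplus_i\g_i$ for the grading by height of roots, and $N_j=N(\qp)\cap G_j$ for $j\ge0$. The letter $k$ denotes an algebraically closed field containing $\F$.

\section{Preliminaries}\label{sec:prelim}

This section fixes the facts on Lie algebras and uniform groups used later.

\subsection{The Lie algebra}

Our bound on $p$ has the following standard consequences (see \cite{Jan}). The exponential $\n\to N$ is an isomorphism over $\zp$. There is a perfect invariant form $\langle\ ,\ \rangle$ on $\g$. The ring $\zp[\g]^G$ is a polynomial ring on homogeneous elements $P_1,\dots,P_r$, whose zero locus in $\g_k$ is the nilpotent cone. At a regular element $x$, the common kernel of the $dP_i$ is $[\g_k,x]$. Nilpotent orbits are separable. A nilpotent element $e$ has a canonical parabolic subalgebra $\mathfrak p$, depending algebraically on $e$ in its orbit, and $e\in\mathfrak p^\perp$. The elements of the orbit with the same $\mathfrak p$ form one orbit of the parabolic subgroup, with tangent space $[\mathfrak p,e]$.

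Call $f\in\g_{-1}\otimes k$ \emph{principal} if all its root components are nonzero. Then $f+\fb_k$ consists of regular elements, and $\mathrm{ad}(f)$ is injective on $\n_k$.

\begin{defn}\label{def:generic}
Let $k$ be the residue field of $C$. The character $\chi$ is \emph{generic} if there are $c\in\m_C\setminus\{0\}$ and a principal $f$ such that, for all $X\in\n$, the element $(\chi(\exp pX)-1)/c$ lies in $\OO_C$ and reduces to $\langle f,X\rangle$.
\end{defn}

Fix a basis $X_1,\dots,X_D$ of $\g$ such that $X_1,\dots,X_d$ span $\n$ and the others span $\overline\fb$. Put $b_i=\exp(pX_i)-1$ and $\Lambda=\F[[G_1]]$. Sending $b_i$ to $\langle X_i,\cdot\rangle$ identifies the graded ring of $\Lambda$, for its maximal ideal $\m_\Lambda$, with $\F[\g]$. The ring $\Lambda$ is Auslander regular, and the grade of a finite module is the codimension of the support of its graded module.

\subsection{Rescaled cochain complexes}\label{ss:laz}

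Let $H$ be a uniform pro-$p$ group with basis $h_1,\dots,h_m$. By Lazard \cite{Laz}, the minimal free resolution of $\F$ over $\F[[H]]$ lifts the Koszul resolution over the graded ring. We use it to define the cochain complex $C^\bullet(H,L)$ of a complete module $L$.

Let $L$ be a torsion-free $\epsilon$-adically complete module over a valuation ring containing $\F$, where $\epsilon$ is a pseudo-uniformizer. Suppose that $(h-1)L\subseteq\epsilon L$ for all $h\in H$. Dividing all differentials by $\epsilon$ gives a complex $C^\bullet_\epsilon(H,L)$. It is isomorphic to $C^\bullet(H,L)$ after inverting $\epsilon$. Modulo $\epsilon$ it is the Koszul complex of the commuting operators $(h_i-1)/\epsilon$. By completeness we get:

\begin{lem}\label{lem:acyclic}
If some $(h_i-1)/\epsilon$ is invertible on $L/\epsilon$, then $H^\bullet(H,L)[1/\epsilon]=0$.
\end{lem}

The inclusion $N_1\subseteq G_1$ lifts to a map of resolutions whose graded map is the inclusion of Koszul resolutions. So restriction $C^\bullet_\epsilon(G_1,L)\to C^\bullet_\epsilon(N_1,L)$ is defined, and modulo $\epsilon$ it is the projection of Koszul complexes.

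\section{Supports of arithmetic modules}\label{sec:supp}

Here we show that an arithmetic module is flat over a power series ring, and we locate the supports of its restrictions to curves.

\subsection{A truncated Hitchin map}

Let $\Fr$ be the Frobenius of $\g_k=\g\otimes_{\zp}k$. For $\theta\in\g_k$ put
\[\theta_\lambda=\theta+\lambda\Fr\theta,\qquad h(\theta)=(P_1(\theta_\lambda),\dots,P_r(\theta_\lambda))\in k[\lambda]^r.\]

\begin{lem}\label{lem:h}
\begin{enumerate}
\item[(a)] $\dim h^{-1}(0)\le d$.
\item[(b)] Let $f$ be principal. There is $\vartheta\in f+\mathfrak t_k$ which is an isolated point of $h^{-1}(h(\vartheta))\cap(f+\fb_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\omega$ be the symplectic form on the Springer resolution $T^*(G/B)$. We first note:

$(*)$ If $\kappa/k$ is a finitely generated field and $(\fb',x)\in T^*(G/B)(\kappa)$, then $\omega$ and the Kirillov form of the orbit of $x$ have the same pullback to $\kappa$.

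Indeed, $G$ has finitely many orbits on a product of two flag varieties, with smooth stabilizers. After a separable extension we can thus write $(\fb',x)=\Ad(g)(\fb_0,e)$, where $\fb_0$ and the parabolic $\mathfrak p$ of $e$ are defined over $k$. For a derivation $\partial$ put $u=g^{-1}\partial g$, and write $\partial e=[q,e]$ with $q\in\mathfrak p$. Since $e\in\mathfrak p^\perp$, the Kirillov form on $\partial,\partial'$ is
\[\langle e,[u+q,u'+q']\rangle=\langle e,[u,u']\rangle-\langle\partial e,u'\rangle+\langle\partial'e,u\rangle .\]
This is the value of $\omega=-d\langle e,g^{-1}dg\rangle$, which proves $(*)$.

Let $\theta\in\g(\kappa)$ be the generic point of a component of $h^{-1}(0)$, and let $2s$ be the dimension of its orbit. The nilpotent element $\theta_\lambda$ lies in a Borel subalgebra $\fb_\lambda$ defined over $\kappa(\lambda)$, inside its canonical parabolic. This extends to a map $\mathbb P^1_\kappa\to G/B$. The point $(\fb_\infty,\Fr\theta)$ gives a map from $\mathrm{Der}(\kappa/k)$ to the tangent space of $T^*(G/B)$. Let $W$ be its kernel and $W'$ its image.

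Derivations kill $\Fr\theta$. So $W'$ is isotropic by $(*)$, and it is orthogonal to the $G$-orbit because the projection to $\g$ is the moment map. The orbit of $\Fr\theta$ also has dimension $2s$. Choose $s$ elements of $\g_\kappa$ spanning a Lagrangian in its tangent space. Together with $W'$ they span an isotropic space of dimension $s+\dim W'$. Hence $\dim W'\le d-s$.

For $\partial,\partial'\in W$, the value $\phi(\lambda)$ of $\omega(\partial,\partial')$ at $(\fb_\lambda,\theta_\lambda)$ is a polynomial in $\lambda$. It is $\lambda$ times the value at $(\fb_\lambda,\theta_\lambda/\lambda)$. The latter point is regular at $\lambda=\infty$, and both tangent vectors vanish there. Thus $\phi=O(\lambda^{-1})$, so $\phi=0$. Taking $\lambda=0$ and using $(*)$, we see that $W$ is isotropic in the tangent space to the orbit of $\theta$. Hence $\dim W\le s$ and $\mathrm{trdeg}(\kappa/k)\le d$.

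(b) The element $f_\lambda$ is principal except at finitely many $\lambda\in k^\times$. Choose $H\in\mathfrak t_k$ such that $H_\lambda$ is regular semisimple at those values, and put $\vartheta=f+H$. Then $\vartheta_\lambda$ is regular for all $\lambda$, and so is $\Fr\vartheta$. Since $d\Fr=0$, the kernel of $dh$ at $\vartheta$ is $L=\bigcap_\lambda[\g_k,\vartheta_\lambda]$.

For $\xi,\xi'\in L$, solve $[u_\lambda,\vartheta_\lambda]=\xi$. As the rank is constant on $\mathbb P^1$, one can do so regularly near any finite $\lambda$, and with $u_\lambda=O(\lambda^{-1})$ near $\infty$. The Kirillov form $\langle u_\lambda,\xi'\rangle$ does not depend on the solution, so it is zero. Hence $\dim L\le d$. As $h$ is constant on $H+\overline\n_k$, we get $L=\overline\n_k$, and $L\cap\fb_k=0$.
\end{proof}

\subsection{Symbols of central elements}

Let $\OO$ be $\OO_E$ or $\OO_E\otimes_{W(\F)}W(k)$, and let $\mathbf A=\OO[[x_1,\dots,x_l]][[G_1]]$. For rational numbers $a>0$ and $0<\delta<1$, filter $\mathbf A$ by $v(p)=1$, $v(x_i)=a$, $v(b_i)=\delta$. The graded ring is a commutative polynomial ring in $x$, $b$ and the symbol $\varepsilon$ of $\varpi$ (\cite[\S4]{ST}). Let $\mathbf A_{a,\delta}$ be the completion of $\mathbf A[1/p]$.

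\begin{lem}\label{lem:stab}
Let $\M$ be a finite $\varpi$-torsion-free $\mathbf A$-module, with fixed generators, and $M=\M/\varpi$. For the quotient filtrations,
\[\gr(\mathbf A_{a,\delta}\otimes_{\mathbf A}\M)=(\gr M)[\varepsilon^{\pm1}]\]
in each of the following cases.
\begin{enumerate}
\item[(i)] The ratio $a/\delta=w$ is fixed, $\delta$ is small, and $M$ is filtered by giving $x^\alpha b^\beta$ the degree $w|\alpha|+|\beta|$.
\item[(ii)] The number $a$ is small, $\delta$ is small in terms of $a$, and $M$ is filtered by the lexicographic order on $(|\alpha|,|\beta|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Lift a graded free resolution of $\gr M$ to a filtered free resolution $F_2\to F_1\to F_0\to M$. As $\M$ is torsion-free, this lifts to a resolution of $\M$. Give each basis vector the weight of its degree. Only finitely many degrees occur. So in the stated ranges all these weights are less than $v(\varpi)$, and in case (ii) their $b$-parts are less than $a$. The leading terms of the matrices are then those of the resolution of $\gr M$. Hence the graded complex over $\mathbf A_{a,\delta}$ is exact in the middle. Its last map is therefore strict, with the stated graded cokernel.
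\end{proof}

Take $\delta=1/(p^m(p-1))$. Then $\log(1+b_i)=pX_i$ has valuation $\frac1{p-1}-m$, and its leading terms are $p^{-m}(b_i^{p^m}+p^{-1}b_i^{p^{m+1}})$. Let $P$ be one of $P_1,\dots,P_r$, and write $P(\theta_\lambda)=\sum_jh_j(\theta)\lambda^j$. Let $Z_P\in U(\g_{\qp})$ be the symmetrization of $P$, a central element. Then $v(Z_P)\to-\infty$ as $m\to\infty$. For large $m$, its symbol is a unit times
\begin{equation}\label{eq:symbol}
\sum_jh_j^{p^m}\,\bar p^{\,-j},
\end{equation}
where the symbol $\bar p$ of $p$ is a nonconstant monomial in $\varepsilon$.

From now on $\M$ is an arithmetic module and $M=\M/\varpi$. Choose $x_1,\dots,x_l\in\m$ lifting a system of parameters of $\T/\varpi$, and put $S=\OO_E[[x_1,\dots,x_l]]$. Then $l\le d'$ and $\T$ is finite over $S$. By (A2), each $Z_P$ satisfies a relation
\begin{equation}\label{eq:monic}
Z_P^{e}+c_1Z_P^{e-1}+\dots+c_e=0,\qquad c_i\in\OO((\mathrm{Spf}\,S)^{\mathrm{rig}}).
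\end{equation}
By continuity and centrality, it holds on the completions of $\M$ used below.

\begin{prop}\label{prop:flat}
We have $l=d'$, and $\M$ is a topologically free $S$-module.
\end{prop}

\begin{proof}
Use case (ii) of Lemma \ref{lem:stab}, with $a$ fixed and $m\to\infty$. The valuations of the $c_i$ do not depend on $m$, so the leading term of \eqref{eq:monic} is $Z_P^e$. By \eqref{eq:symbol}, all $h_j$ vanish on the support of $\gr M$. The part of $\gr M$ of $x$-degree zero is $\gr(M/(x)M)$. By Lemma \ref{lem:h}(a), the $\Lambda$-module $M/(x)M$ has grade at least $d'$.

The Koszul complex of $x$ on $M$ consists of finite free $\Lambda$-modules in degrees $[-l,0]$. By Artin--Rees, its cohomology groups are subquotients of finite sums of modules $M/(x)^jM$, so they have grade at least $d'$. The $\Lambda$-dual complex therefore has no cohomology below degree $d'$. It is not exact, so $l=d'$, and it resolves a module of grade at least $d'$. Dualizing again, the Koszul complex has cohomology only in degree $0$. Thus $\mathrm{Tor}_1^S(\F,\M)=0$, and a compact module with this property is topologically free.
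\end{proof}

A \emph{curve} is a continuous $\F$-algebra map $\eta:S/\varpi\to k[[t]]$. Let $\KK_\eta$ be the Koszul complex of the $x_i-\eta(x_i)$ on $k[[t]]\ho_\F M$, in degrees $[-d',0]$, and let $M_\eta=H^0(\KK_\eta)$. By Proposition \ref{prop:flat}, $\KK_\eta$ is a finite free resolution of $M_\eta$ over $k[[t]][[G_1]]$.

\begin{prop}\label{prop:fibres}
Let $w\ge1$ be an integer, and filter $M_\eta$ by $v(t)=1$, $v(b_i)=w$. On the fibre at $t=1$ of the support of $\gr M_\eta$, the map $h$ takes finitely many values.
\end{prop}

\begin{proof}
Lift $\eta$ to $S\to\OO[[t]]$, with $\OO=\OO_E\otimes_{W(\F)}W(k)$. By Proposition \ref{prop:flat}, $\OO[[t]]\ho_S\M$ is a torsion-free lift of $M_\eta$. Apply case (i) of Lemma \ref{lem:stab} to it. The symbol $\sigma$ of $Z_P$ is transcendental over $k(t,\varepsilon)$. So the symbol of the left side of \eqref{eq:monic} is $\Phi(\sigma)$, for a nonzero polynomial $\Phi$ with homogeneous coefficients in $k[t,\varepsilon^{\pm1}]$. By homogeneity $\Phi$ is still nonzero at $t=1$. As $\Phi(\sigma)$ kills $(\gr M_\eta)[\varepsilon^{\pm1}]$, the function $\sigma$ takes finitely many values in $k[\varepsilon^{\pm1}]$ on the fibre. By \eqref{eq:symbol}, each $h_j$ takes finitely many values.
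\end{proof}

\section{Nonvanishing of twisted Jacquet modules}\label{sec:nonvan}

This section proves Theorem \ref{thm:A}. Fix a generic $\chi$, with $c$ and $f$ as in Definition \ref{def:generic}. Fix $\vartheta$ as in Lemma \ref{lem:h}(b), and an $\F$-linear section $k\subset\OO_C$ of the residue map. Enlarging $C$ changes $J_\chi(\pi)$ by a faithfully flat base change, so we may do so freely.

\subsection{Choice of a curve}

Let $F=k'((t))$ be a valued extension of $k((c))$, with $k'\supseteq k$ algebraically closed. Filter $\OO_F[[G_1]][1/t]$ by $v(t)=1$ and $v(b_i)=v(c)$. Let $\mathcal D$ be the unit ball of its completion. Then $\mathcal D/t=k'[\g]$, with $b_i/c\mapsto\langle X_i,\cdot\rangle$. Put
\[y_i=b_i/c-\langle X_i,\vartheta\rangle,\]
and let $\RR$ be the completion of $\mathcal D$ at the two-sided ideal $(t,y_1,\dots,y_D)$. Its elements are the power series over $\OO_F$ in the ordered monomials $y^\alpha$. It is a Noetherian local ring, and $\RR/t=k'[[y]]$. Two applications of the graded criterion for flatness (\cite[Proposition 1.2]{ST}) show that $\RR[1/t]$ is flat over $\OO_F[[G_1]]$.

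\begin{lem}\label{lem:curve}
There are such a field $F$ and a curve $\eta:S/\varpi\to\OO_F$ with $\RR[1/t]\otimes M_\eta\ne0$.
\end{lem}

\begin{proof}
Let $\RR_0$ be the ring attached to $k((c))$. The weights $v(c)=3$, $v(y_i)=1$ define a valuation on $\RR_0$ with polynomial graded ring. Let $Q$ be its completed skew field of fractions. It is discretely valued, and \emph{lattice} will mean a finitely generated spanning module over its ring of integers $Q^\circ$.

The commutative ring $k[[c]][x]$ acts $Q$-linearly on the finite dimensional space $Q\otimes_\Lambda M$. Let $Z$ be a simple quotient for the two actions. Nonzero operators from $k[[c]][x]$ are invertible on $Z$, so they generate a field $\mathcal F$. Let $L$ be a lattice in $Z$ containing the image of $M$.

For $g\in\mathcal F^\times$, either $g$ is power-bounded or $g^{-1}$ is topologically nilpotent. Indeed, the vectors with bounded forward orbit form an invariant subspace. If it is zero, then $\bigcap_{i\ge0}g^{-i}L=0$, so $\bigcap_{0\le i\le j}g^{-i}L\subseteq cL$ for some $j$ by completeness. This says that $\|z\|\le|c|\max_{1\le i\le j}\|g^iz\|$ for all $z$, whence $g^{-i}\to0$.

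So the power-bounded elements form a valuation ring $\mathcal V\subset\mathcal F$. The generalized index $g\mapsto[L:gL]\in\mathbb Z$ is a homomorphism, zero on units of $\mathcal V$ and positive on nonzero non-units. Thus $\mathcal V$ is a discrete valuation ring.

Next, $\mathcal VL$ is a lattice. Otherwise, as $Q$ is complete, it contains a $Q$-line, and then $\mathcal VL=Z$ by simplicity. So $c^{-1}L\subseteq\mathcal V'L$ for a finitely generated subring $\mathcal V'\subseteq\mathcal V$. But $\mathcal V'L$ is a lattice, and it cannot be stable under $c^{-1}$.

Hence the completion $k_1[[t]]$ of $\mathcal V$ acts on $\mathcal VL$; we choose the coefficient field $k_1$ to contain $k$. The $x_i$ lie in its maximal ideal, since a power of $x_i$ maps $M$ into $\m_\Lambda M$. Let $k'$ be an algebraic closure of $k_1$. We obtain $F$ and $\eta$. The module $k'[[t]]\ho_{k_1[[t]]}\mathcal VL$ is a $t$-torsion-free $\RR$-module, and it receives a nonzero map from $M_\eta$.
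\end{proof}

We fix such $F$ and $\eta$, write $\KK=\KK_\eta$, and enlarge $C$ so that it contains $F$ over $k((c))$.

\subsection{A bounded pairing}

Call $H\subset G(\qp)$ \emph{small} if it is open in a conjugate of $G_1$. The complex
\[\check\KK=\Hom_{\OO_F[[H]]}(\KK,\OO_F[[H]])\]
is canonically independent of the small group $H$, and carries an action of $G(\qp)$ (cf.\ \cite{Koh}). We turn right actions into left actions by inversion. Put $\check M_\eta=H^{d'}(\check\KK)$.

Small groups are Poincar\'e duality groups of dimension $D$, and compact open subgroups of $N(\qp)$ are such groups of dimension $d$. In both families we choose orientations compatible with corestriction. The terms of $\KK\ho_{\OO_F}\check\KK$ are topologically free for the diagonal action. So their cohomology is concentrated in degree $D$, where it is the module of coinvariants. This gives
\[R\Gamma(H,\KK\ho\check\KK)\cong\End^\bullet_{\OO_F[[H]]}(\KK)[-D].\]
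Restriction to an open subgroup is the transfer on coinvariants. Writing the identity in dual bases, we see that the transfer sends the identity to the identity. Through $\KK\ho\check\KK\to M_\eta\ho\check M_\eta[-d']$, we obtain classes
\[\beta_H\in H^d(H,M_\eta\ho\check M_\eta)\]
which are compatible with restriction.

Let $\Pi$ and $\check\Pi$ be the spaces of continuous $\OO_F$-linear maps from $M_\eta$ and $\check M_\eta$ to $C$, with the supremum norm. A compact open subgroup $N'\subset N(\qp)$ lies in a small group $H$. For $v\in\Pi(\chi)^{N'}$ and $\check v\in\check\Pi(\chi^{-1})^{N'}$, the functional $v\otimes\check v$ is $N'$-invariant. We put
\[(v,\check v)_{N'}=(v\otimes\check v)_*(\beta_H|_{N'})\in H^d(N',C)=C.\]
This does not depend on $H$. Since $H^d(N',\OO_C)=\OO_C$, we have
\begin{equation}\label{eq:bound}
|(v,\check v)_{N'}|\le\|v\|\,\|\check v\|.
\end{equation}
By the projection formula, restriction in one variable is adjoint to corestriction in the other.

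\subsection{Nondegeneracy}

We need the following form of local duality, which goes back to Scheja--Storch \cite{SS}. Let $R=k'[[z_1,\dots,z_m]]$. Let $U$ be a bounded complex of finite free $R$-modules with cohomology of finite length, and let $\check U$ be its dual. Write $\mathrm{Kos}^\bullet$ for the Koszul cochain complex of the $z_i\otimes1-1\otimes z_i$. There are maps
\[\End^\bullet_R(U)[-m]\xleftarrow{\ \sim\ }\mathrm{Kos}^\bullet(U\ho_{k'}\check U)\longrightarrow U\ho_{k'}\check U.\]

\begin{lem}\label{lem:bez}
The image of the identity in $H^m(U\ho\check U)$ induces isomorphisms $H^i(U)^*\cong H^{m-i}(\check U)$.
\end{lem}

\begin{proof}
The construction comes from a morphism $R[-m]\to R\ho R$ in the derived category of bimodules. So the maps are natural and compatible with long exact sequences. It is therefore enough to treat the Koszul resolution of $k'$, and by K\"unneth we may take $m=1$. Then $U$ is $Re_1\to Re_0$, $e_1\mapsto ze_0$. The identity lifts to a signed sum of $e_0\otimes e_0^*$ and $e_1\otimes e_1^*$, whose differential is $\pm(z\otimes1-1\otimes z)\,e_0\otimes e_1^*$. Its image is thus $\pm e_0\otimes e_1^*$.
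\end{proof}

\begin{prop}\label{prop:nondeg}
There are $v\in\Pi(\chi)^{N_1}$ and $\check v\in\check\Pi(\chi^{-1})^{N_1}$ with $(v,\check v)_{N_1}\ne0$, which extend to continuous $\OO_C$-valued functionals on $\RR\otimes M_\eta$ and $\check M_\eta\otimes\RR$.
\end{prop}

\begin{proof}
Let $X\ne0$ be the maximal $t$-torsion-free quotient of $\RR\otimes M_\eta$. Let $P$ be a finite free resolution of $X$ over $\RR$, with dual $\check P$. By flatness, $P[1/t]$ is homotopy equivalent to $\RR[1/t]\otimes\KK$.

\emph{Step 1: the special fibre.} The equations $y_1=\dots=y_d=0$ define $f+\fb$. By Proposition \ref{prop:fibres}, $X/t$ is supported in the fibre of $h$ through $\vartheta$. By the choice of $\vartheta$, the complex
\[U=P/(t,y_1,\dots,y_d)P\]
over $k'[[y_{d+1},\dots,y_D]]$ has cohomology of finite length. In particular $\dim X/t\le d$. If $\dim X/t<d$, then $\check P/t$ and hence $\check P$ have no cohomology in degrees $\le d'$. As $\check\KK$ lies in degrees $[0,d']$, this would force $X[1/t]=0$. So $y_1,\dots,y_d$ is a system of parameters of $X/t$. The Euler characteristic of $U$ is the corresponding multiplicity, which is positive.

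\emph{Step 2: twisted coinvariants.} For $i\le d$, the character $\chi$ takes on $y_i$ a value in $\m_C$. So it extends to the closed subalgebra of $\RR$ generated by $y_1,\dots,y_d$. Let $P_\chi$ and $\check P_\chi$ be the completed base changes of $P$ and $\check P$ to $\OO_C$ along this extension. Their terms are finite sums of copies of $\OO_C[[y_{d+1},\dots,y_D]]$.

Choose $\epsilon\in\m_C$ dividing $t$ and the $\chi(y_i)$. Modulo $\epsilon$, the two complexes are the base changes of $U$ and $\check U$ to $\OO_C/\epsilon$. The complexes $U$ and $\check U$ split continuously over $k'$. By the homological perturbation lemma, $P_\chi$ and $\check P_\chi$ are continuously homotopy equivalent to complexes of finite free $\OO_C$-modules, and $P_\chi$ has the same Euler characteristic as $U$.

\emph{Step 3: the class of the identity.} The group $G_1$ acts trivially on $P\ho\check P$ modulo $c$. Modulo $t$, the complex $C^\bullet_c(G_1,P\ho\check P)$ of \S\ref{ss:laz} is the Koszul complex of the $y_i\otimes1-1\otimes y_i$. So contraction in top degree is a quasi-isomorphism from it to $\End^\bullet_\RR(P)[-D]$. Consider the maps
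\[C^\bullet_c(G_1,P\ho\check P)\to C^\bullet_c(N_1,P\ho\check P)\to(P\ho\check P)_{N_1}[-d]\to P_\chi\ho\check P_\chi[-d],\]
and let $\gamma\in H^{d'}(P_\chi\ho\check P_\chi)$ be the image of the identity.

Modulo $\epsilon$, the composite first takes the top Koszul degree in the variables $y_1,\dots,y_d$ and sets these variables to zero. This is compatible with contraction, and sends $\mathrm{id}_P$ to $\mathrm{id}_U$. It then takes Koszul degree zero in the remaining variables. So $\gamma$ reduces to the class of Lemma \ref{lem:bez}. Hence $\gamma$ defines a quasi-isomorphism $P_\chi^*\to\check P_\chi[d']$ of perfect $\OO_C$-complexes.

Now invert $t$. The cohomology of $P_\chi$ is nonzero and lies in degrees $\le0$. That of $\check P_\chi$ lies in degrees $\le d'$. By duality they are concentrated in degrees $0$ and $d'$, and $\gamma$ is a nonzero element of their tensor product. Choose functionals $v,\check v$ on these two finite dimensional spaces with $(v\otimes\check v)(\gamma)\ne0$. They define continuous functionals on $\RR\otimes M_\eta$ and $\check M_\eta\otimes\RR$, which we rescale to be integral. The equivalence $P[1/t]\simeq\RR[1/t]\otimes\KK$ matches the classes of the identity. So $(v,\check v)_{N_1}$ is a nonzero multiple of $(v\otimes\check v)(\gamma)$.
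\end{proof}

\subsection{Orthogonality of translates}

\begin{lem}\label{lem:X}
Let $n\in N(\qp)\setminus N_0$. There is $X\in\g$ such that $\Ad(n^{-1})X\in\g+X^+$, where $X^+\in\n[1/p]$ has height one component $p^{-1}Z$ with $Z\in\g_1$ and $\langle f,Z\rangle\ne0$.
\end{lem}

\begin{proof}
Write $\log n=\sum_i\nu_i$ with $\nu_i\in\g_i[1/p]$, and put $s=\max_i(-v_p(\nu_i)/i)>0$. Let $m$ be the least index attaining the maximum, and let $\nu=p^{sm}\nu_m$. Then $[f,\nu]\ne0$ in $\g_k$. So there is $Y\in\g_{1-m}$ with $\langle f,[Y,\nu]\rangle\ne0$. Put $X=p^{sm-1}Y$.

For $0<i<m$, the component of $\Ad(n^{-1})X$ of height $1-m+i$ has valuation greater than $sm-1-si>-1$, so it is integral. In height one, the terms involving $\nu_1,\dots,\nu_{m-1}$ also have valuation greater than $-1$. The remaining term is $p^{-1}[Y,\nu]$.
\end{proof}

\begin{prop}\label{prop:orth}
Let $v,\check v$ be as in Proposition \ref{prop:nondeg}. For $n\in N(\qp)\setminus N_1$ and $N'=N_1\cap nN_1n^{-1}$, we have $(v,n\check v)_{N'}=0$.
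\end{prop}

\begin{proof}
Suppose first that $n\in N_0$. Then $n$ normalizes $G_1$. Moreover $\Ad(n)\vartheta\ne\vartheta$, as one sees by applying $\mathrm{ad}(f)$ to the lowest nonzero component of $\log n$ modulo $p$. Let $\RR'$ be the ring attached to $\Ad(n)\vartheta$. The pairing depends only on the image of the identity class in the $G_1$-cohomology of $(\RR\otimes\KK)\ho(\check\KK\otimes\RR')$. Choose $i$ such that $\langle X_i,\cdot\rangle$ separates the two points. Then $b_i/c$, acting diagonally, is invertible on each term. We conclude by Lemma \ref{lem:acyclic}.

Suppose now that $n\notin N_0$. Let $j$ be large, $c_j=c^{p^{j-1}}$, and let $I_j$ be the augmentation ideal of $\F[[G_j]]$. Put
\[L=\sum_{i\ge0}c_j^{-i}\OO_CI_j^iv\subset\Pi,\]
and define $\check L\subset\check\Pi$ in the same way. As $I_j\subseteq c_j\RR$, the elements of $L$ are integral on $\RR\otimes M_\eta$. So $L$ and $\check L$ are bounded and equicontinuous.

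The group $G_j$ acts trivially on $L/c_j$. Conjugation by $N_1$ is trivial on $I_j^i/I_j^{i+1}$. Hence $L$ is stable under $H_j=G_jN_1$, and $u\in N_1$ acts on $L/c_j$ by the scalar $\chi(u)^{-1}$. Likewise $u$ acts on $\check L/c_j$ by $\chi(u)$.

Put $H=H_j\cap nH_jn^{-1}$, a small group containing $N'$. Its normal subgroup $H'=H\cap G_j$ lies between $G_{j+j_0}$ and $G_j$, where $j_0$ depends only on $n$. So $H'$ is uniform for $j>j_0$. The functional $v\otimes n\check v$ factors through the continuous $H$-equivariant map
\[M_\eta\ho\check M_\eta\longrightarrow\mathcal B=\Hom_{\OO_C}(L\otimes n\check L,\OO_C).\]
The group $H'$ acts on $\mathcal B/c_j$ by a character $\psi$.

Take $X$ from Lemma \ref{lem:X}, and put $g=\exp(p^jX)\in G_j$. For large $j$, the Campbell--Hausdorff formula gives $n^{-1}gn\in G_j\exp(p^jX^+)\subset H_j$. So $g\in H'$, and
\[|\psi(g)-1|=|\chi(\exp p^{j-1}Z)-1|=|c|^{p^{j-2}}>|c_j|.\]
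Choose $\epsilon$ with $|\epsilon|=\max_{H'}|\psi-1|$. The maximum is attained on a basis element of $H'$, and $|c_j|<|\epsilon|<1$. By Lemma \ref{lem:acyclic}, $H^\bullet(H',\mathcal B)$ is torsion. By Hochschild--Serre so is $H^\bullet(H,\mathcal B)$, and the pairing vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $N''\supseteq N_1$ be a compact open subgroup of $N(\qp)$, and write $\cores$ for corestriction from $N_1$ to $N''$. By adjunction, the double coset formula and Proposition \ref{prop:orth},
\[(\cores v,\cores\check v)_{N''}=\sum_{n\in N_1\backslash N''/N_1}\chi(n)^{-1}(v,n\check v)_{N_1\cap nN_1n^{-1}}=(v,\check v)_{N_1}.\]
By \eqref{eq:bound}, $\|\cores v\|\ge|(v,\check v)_{N_1}|/\|\check v\|$. So these norms decrease to a positive limit as $N''$ grows. Rescale $v$ so that the limit lies strictly between $|\pu|$ and $1$. Restriction to $M$ embeds $\Pi$ isometrically in $M^\vee\ho_\F C$. For large $N''$, the vector $\cores v$ thus defines a class in $J_\chi(M^\vee)$ which is not killed by $\m_C$.

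Finally, $J_\chi$ is left exact and commutes with filtered colimits. The representation $M^\vee$ is the union of the $M^\vee[\m^i]$, whose successive quotients embed in finite sums of copies of $\pi$. If $\m_C$ killed $J_\chi(\pi)$, it would kill $J_\chi(M^\vee)$, because $\m_C^2=\m_C$.
\end{proof}

\section{Exchanging two points of the Fargues--Fontaine curve}\label{sec:legs}

We now express twisted Jacquet modules of $\widetilde H$ in a form which is symmetric in two untilts. We work over $\overline\F_p\supset\F$, and refer to \cite{FS} for the curve and for $\Bun_G$.

\subsection{Two inputs}

Let $\Sh$ be the diamond of the Shimura variety of tame level $U^p$ and infinite level at $p$. Let $\Fl$ be the flag variety, viewed as a space of minuscule modifications of the trivial $G$-bundle. By \cite[Theorem I]{DvHKZ}, there is a v-stack $\Igs\to\Bun_G$ with
\begin{equation}\label{eq:igs}
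\Sh=\Igs\times_{\Bun_G}\Fl .
\end{equation}
This is compatible with $G(\qp)$, with Hecke correspondences away from $p$, and with Frobenius (\cite[Definition 5.4]{Kim}). The last compatibility means that the descent of $\Fl$ to $\mathrm{Div}^1_K=\Spd\cp/W_K$ induces the usual Weil descent datum on $\Sh$.

We use Mann's six functors for almost $\OO^+/\pu$-modules (\cite{Man}), extended to quotients by $p$-adic Lie groups in \cite{HM}. The functors $f_!$ compose, commute with base change, and satisfy the projection formula. For proper $f$ one has $f_!=f_*$, and for \'etale $f$ the functor $f_!$ is left adjoint to $f^*$. From now on $S=\Spa(R,R^+)$ denotes a totally disconnected perfectoid space over $C$, and $R\Gamma_c$ is $f_!$ for the map to $S$. Isomorphisms are meant in the almost sense. We define $J_\chi$ over $S$ by \eqref{eq:J}, with $R^+$ in place of $\OO_C$.

Two consequences will be needed. First, excision holds for an open subspace stable under specialization and its closed complement. Indeed this can be checked on a totally disconnected space, where such an open is a union of clopens. Secondly, let $\Gamma$ be $\qp$ or $N(\qp)$, acting on $Y$. Since the maps $[Y/\Gamma']\to[Y/\Gamma]$ are \'etale,
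\begin{equation}\label{eq:colim}
R\Gamma_c([Y/\Gamma],-)=\varinjlim_{\Gamma'}R\Gamma_c([Y/\Gamma'],-),
\end{equation}
the colimit being over compact open subgroups, along the trace maps.

We also use the primitive comparison theorem \cite[Theorem 5.1]{Sch13}: the $\OO^+/p$-cohomology of a smooth proper variety is almost its $\F_p$-cohomology tensored with $\OO^+/p$. With excision, it shows that $R\Gamma_c$ of an affine space is invertible.

\subsection{Characters as line bundles}

Recall that $H^0(\OO(1))=1+\OO^{\circ\circ}$ as v-sheaves. A torsor under this group gives an invertible $\OO^+/\pu$-module. A point $x:S\to\Spd\cp$ defines a divisor on the curve, again written $x$. The torsor
\[H^0(\OO(1)(x))\longrightarrow H^0(\OO(1)(x)/\OO(1))\cong\mathbb A^1\]
gives an invertible module $\mathcal A$ on the affine line over the untilt.

\begin{lem}\label{lem:A1}
$R\Gamma_c(\mathbb A^1,\mathcal A)=0$.
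\end{lem}

\begin{proof}
The torsor comes from $\Spd\cp$, and the claim does not depend on $\pu$. So we may assume $S=\Spa C$. Let $\zeta\in1+\m_C$ be a section of $\OO(1)$ with divisor $x$, and choose $w\in1+\m_C$ outside $\zeta^{\qp}$. The section $w$ does not vanish at $x$. Multiplication by it identifies our torsor with the pushout, along $a\mapsto w^a$, of the $\qp$-torsor $H^0(\OO(x))\to\mathbb A^1$. The latter is the perfected open disc $\mathbb D=\{|z-1|<1\}$, on which $a$ acts by $z\mapsto\zeta^az$.

Apply excision in the canonical compactification of the perfected circle $|z|=1$. With $\Omega=(\OO_C/\pu)[z^{\pm1/p^\infty}]$, we get
\[R\Gamma_c(\mathbb D,\OO^+/\pu)=\big(\Omega[\tfrac1{z-1}]/\Omega\big)[-1].\]
Write the difference of the expansions of a function at $0$ and at $\infty$ as $\sum_s\phi(s)z^s$. For $(1-z^{1/p^i})^{-j-1}$ one finds $\phi(s)=\binom{p^is+j}{j}$ on $p^{-i}\mathbb Z$, and zero elsewhere. By Mahler's theorem, this identifies $\Omega[\frac1{z-1}]/\Omega$ with $C_c^\infty(\qp,\OO_C/\pu)$. The element $a$ acts by multiplication by $s\mapsto\zeta^{as}$.

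The number $\delta=\inf_{s\in\qp}|\zeta^s-w|$ is positive, because $\zeta^{\qp}$ is closed in $1+\m_C$. For $a=p^{-m}$ we have $|\zeta^{as}-w^{\pm a}|\ge\delta^{1/p^m}$ for all $s$. So the $w$-twisted cohomology of $p^{-m}\zp$ is killed by the elements of absolute value at most $\delta^{1/p^m}$. The colimit \eqref{eq:colim} is therefore almost zero.
\end{proof}

For a $T$-bundle $\EE$ on the curve over $S$, let $\Bun_N^\EE$ be the stack of $B$-bundles whose induced $T$-bundle is identified with $\EE$. Let $\g_{1,\EE}$ be the twist of $\g_1=N/[N,N]$ by $\EE$. A point of $\Bun_N^\EE$ gives a $\g_{1,\EE}$-torsor on the curve. Given $\sigma:\g_{1,\EE}\to\OO(1)$, we push this torsor out and take its sections. This defines an invertible module $\LL_\sigma$ on $\Bun_N^\EE$.

If $\EE$ is trivial, then $\Bun_N^\EE=[S/N(\qp)]$, and $\LL_\sigma$ is the character $\chi_\sigma$ induced by $\sigma$ on global sections. We say that $\sigma$ is \emph{nondegenerate at $x$} if it is an isomorphism on each simple root line in the fibre at $x$.

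For a cocharacter $\nu$ of $T$, let $\OO(\nu x)$ be the corresponding modification of the trivial $T$-bundle. We normalize it so that the root line of $\alpha$ acquires a pole of order $\langle\alpha,\nu\rangle$ at $x$. The $T$-fixed points of $\Fl$ are the $\OO(\nu x)$, for $\nu$ in a minuscule Weyl orbit. Let $\nu_0$ be the antidominant member. It is defined over $K$.

Fix a $T$-bundle $\EE$ coming from an isocrystal, and an isomorphism $\EE\cong\OO(-\nu_0x)$ over $\Spd\cp$ for the tautological point $x$. For every $x:S\to\Spd\cp$ we get a meromorphic section $\iota_x$ of $\EE$. For every $T$-bundle $\EE'$ it induces a regular map $\g_{1,\EE'}\to\g_{1,\EE'\EE}$, which is an isomorphism away from $x$. Put
\[\mathcal W=\Igs\times_{\Bun_G}\Bun_N^{\EE^{-1}}.\]
This stack does not depend on any untilt.

\subsection{The exchange isomorphism}

Write $\Sh_x$ for the pullback of $\Sh$ along $x$.

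\begin{prop}\label{prop:CS}
If $\sigma:\g_1\otimes\OO\to\OO(1)$ is nondegenerate at $x$, then there is a canonical Hecke-equivariant isomorphism
\[R\Gamma_c(\mathcal W,\LL_{\sigma\iota_x})\xrightarrow{\ \sim\ }R\Gamma_c([\Sh_x/N(\qp)],\chi_\sigma).\]
\end{prop}

\begin{proof}
Let $\Fl_\nu$ be the $N$-orbit of the fixed point $\nu$. A reduction to $B$ passes through a modification, so we have a map over $\Bun_G$
\[q_\nu:[\Fl_\nu/N(\qp)]\longrightarrow\Bun_N^{\OO(\nu x)}.\]
Since $N$-bundles are v-locally trivial, its fibre over a $B$-bundle is the whole Schubert cell of modifications of type $-\nu$. Locally on the base, this is an affine space with coordinates $u_\beta$, indexed by the positive roots with $\langle\beta,\nu\rangle=1$. The point $(u_\beta)$ is obtained from the origin by regluing at $x$ along the root elements with simple poles of residues $u_\beta$.

For $\nu=\nu_0$ there are no such roots, so $q_{\nu_0}$ is an isomorphism. The cell $\Fl_{\nu_0}$ is open. On it, the $\g_1$-torsor of the original bundle is the pushout along $\iota_x$ of that of the modified bundle. By \eqref{eq:igs}, $\mathcal W$ is thus an open substack of $[\Sh_x/N(\qp)]$, on which $\chi_\sigma$ restricts to $\LL_{\sigma\iota_x}$. By excision, it remains to show that the other strata contribute nothing.

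Let $\nu\ne\nu_0$. Some simple root $\alpha$ has $\langle\alpha,\nu\rangle=1$. Regluing changes the $\OO(1)$-torsor by the one with polar part $\ell(u)=\sum_\alpha\sigma_\alpha(x)u_\alpha$. Here the sum is over such simple roots, and $\sigma_\alpha(x)$ is the restriction of $\sigma$ to the root line. So on the fibre, $\chi_\sigma$ is $\ell^*\mathcal A$, up to a module from the base. The linear form $\ell$ is surjective by nondegeneracy. Lemma \ref{lem:A1} gives $q_{\nu!}\chi_\sigma=0$.

Let $q:\mathcal Z\to\mathcal Z'$ be the base change of $q_\nu$ to $\Igs$, so that $\mathcal Z$ is our stratum. The object $\omega=q_!(\OO^+/\pu)$ is invertible. Put $\mathcal G=\chi_\sigma\otimes q^*\omega^{-1}$, so that $q_!\mathcal G=0$. For the two projections of $\mathcal Z\times_{\mathcal Z'}\mathcal Z$, base change gives
\[p_{1!}p_1^*\mathcal G=\chi_\sigma,\qquad p_{2!}p_1^*\mathcal G=q^*q_!\mathcal G=0.\]
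Both have the same $R\Gamma_c$, so $R\Gamma_c(\mathcal Z,\chi_\sigma)=0$.
\end{proof}

Given $u:\g_{1,\EE}\to\OO(1)$, write $\chi_x$ for the character attached to $u\iota_x$.

\begin{cor}\label{cor:swap}
Assume \eqref{eq:conc}. Let $x,y:S\to\Spd\cp$ be such that $u\iota_y$ is nondegenerate at $x$ and $u\iota_x$ is nondegenerate at $y$. There is an isomorphism, functorial in $S$,
\[J_{\chi_y}(\widetilde H[\m])\cong J_{\chi_x}(\widetilde H[\m]),\]
in which $\widetilde H$ is the cohomology of $\Sh_x$ on the left and of $\Sh_y$ on the right.
\end{cor}

\begin{proof}
For compact open $N'$, the space $\Sh_x/N'$ is proper over $S$. By primitive comparison, its cohomology with coefficients in $\chi_y$ is the $N'$-cohomology of $R\Gamma(\Sh_{\cp},\F)\otimes_\F(R^+/\pu)(\chi_y)$. Trace maps correspond to corestrictions. By \eqref{eq:conc}, \eqref{eq:colim} and Proposition \ref{prop:CS},
\[J_{\chi_y}(\widetilde H)\cong H^n_c(\mathcal W,\LL_{u\iota_y\iota_x})_\m .\]
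The right side is symmetric in $x$ and $y$, since $\iota_x\iota_y=\iota_y\iota_x$. Now take $\m$-torsion, using that $J$ is left exact.
\end{proof}

\section{Recovering the Galois representation}\label{sec:V}

In this last section we fix $x$ and let $y$ vary.

\subsection{The functor $\V$}

Take $C$ spherically complete, with value group $\mathbb R_{>0}$. Choose $x,z:\Spa C\to\Spd\cp$ defining different points of the curve, and sections $t_x,t_z$ of $\OO(1)$ with these divisors. A pinning of $G$ gives a linear form $\ell:\g_1\to\zp$ which is nonzero modulo $p$ on every simple root line. As $\nu_0$ is minuscule, we can write $t_x\ell=u_x\iota_x$ and $t_z\ell=u_z\iota_z$. The character attached to $t_x\ell$ is generic, and $u_z$ is nondegenerate at $x$. So for large $m$, the map
\[u=u_x+p^mu_z\]
is nondegenerate at $x$, and its character $\chi_x$ is generic. We fix such a $u$.

Let $\mathcal U\subset\Spd\cp\times\Spa C$ be the locus of those $y$ which differ from $x$ on the curve, and at which $u\iota_x$ is nondegenerate. Corollary \ref{cor:swap} applies over $\mathcal U$. Let $\mathcal Y_C$ be the usual covering of the curve, with diamond $\Spd\breve{\mathbb Q}_p\times\Spa C$. Then $\mathcal U$ is the preimage of the nonvanishing locus of a nonzero function $g$ on $\mathcal Y_C$, namely the product of $t_x$ and the root components of $u\iota_x$.

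The Weil group $W_K$ acts on $\mathcal U$ through the first factor. For $w\in W_K$ we have $\iota_{wy}=\tau(w)\iota_y$ with $\tau(w)\in T(\qp)$. The action of $\tau(w)$ on $\pi$ therefore identifies $J_{\chi_{wy}}(\pi)$ with $J_{\chi_y}(\pi)$. Write $J_*=\Hom(\m_C,J)$ for the almost elements of a module $J$.

\begin{defn}
Consider the families of elements of $J_{\chi_y}(\pi)_*$, indexed by the totally disconnected spaces $y:S\to\mathcal U$, which are compatible with pullback. The group $W_K$ acts on them. We let $\V(\pi)$ be the module of families fixed by an open subgroup of finite index. It is a discrete $\gal$-module.
\end{defn}

\begin{lem}\label{lem:const}
Let $J$ be an $\OO_C/\pu$-module and $L/K$ a finite extension. Every section $s$ of the v-sheaf $(J\otimes_{\OO_C}\OO^+)_*$ on $\mathcal U$ which is fixed by $W_L$ lies in $J_*$.
\end{lem}

\begin{proof}
Subtract from $s$ its value at a $C$-point. We must then show that $s=0$. As $C$ is spherically complete, finitely generated submodules of $J$ are sums of cyclic modules, and $C/\OO_C$ is injective. So the maps $J\to C/\OO_C$ detect the vanishing of $s$. It is therefore enough to show that a bounded $W_L$-invariant section $s$ of $(\OO/\OO^+)_*$ is constant.

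The tilt of the completion of $L^{\mathrm{ur}}(\mu_{p^\infty})$ is $\overline\F_p((T^{1/p^\infty}))$. So $s$ descends to $\mathbb D^*\setminus\Sigma$, where $\mathbb D^*$ is the perfected punctured open disc over $C$, and $\Sigma=\{g=0\}$. The set $\Sigma$ meets each closed annulus in a compact set of $C$-points, lying on finitely many circles. On affinoids, $s$ lifts to a function up to an error of norm arbitrarily close to $1$. So $\phi=\max(1,|s|)$ is a well defined bounded function on points of rank one.

Let $A$ be a closed annulus whose boundary circles avoid $\Sigma$. Remove from $A$ the open discs of small radius $\rho$ about the points of $\Sigma$. On the resulting affinoid, $\phi^j|g|$ attains its maximum on the Shilov boundary, for every $j\ge1$. This is the maximum principle on the untilt, applied to $g$ and to $g$ times powers of sharps of lifts of $s$. As $\rho\to0$, the values at the new boundary points tend to zero. Letting $\rho\to0$ and then $j\to\infty$, we get
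\begin{equation}\label{eq:max}
\sup_{A\setminus\Sigma}\phi\le\max_{\partial A}\phi,
\end{equation}
where $\partial A$ consists of the two Gauss points.

A Frobenius element of $W_L$ preserves $\phi$ and acts on the line of Gauss points by a nontrivial translation. With \eqref{eq:max}, this shows that $\phi$ is constant on that line. Now take an annulus of positive width which avoids $\Sigma$, and subtract from $s$ its constant Laurent coefficient there. The preceding argument still applies. The Gauss norm of a nonzero series without constant term is not constant on any interval. So $\phi=1$ on the line, and hence everywhere by \eqref{eq:max}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Over $\mathcal U$, Corollary \ref{cor:swap} gives
\[\overline V\otimes_\F J_{\chi_y}(\pi)\cong\overline V\otimes_\F J_{\chi_x}(\pi)\otimes_{\OO_C}\OO^+ ,\]
where $J_{\chi_x}(\pi)$ is formed over $C$. We compare the actions of $w\in W_K$. Replacing $y$ by $wy$ multiplies $u\iota_y\iota_x$ by $\tau(w)$. This is undone by the automorphism of $\mathcal W$ which changes the identification of the $T$-bundle by $\tau(w)$.

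In the chart $\mathcal W\subset[\Sh_x/N(\qp)]$, that automorphism is the action of $\tau(w)\in G(\qp)$. So on the left we find the action defining $\V(\pi)$, and the trivial action on $\overline V$. The charts attached to $y$ and $wy$ already differ by the same automorphism. So on the right we find the descent datum $\Sh_{wy}\cong\Sh_y$, that is, the Galois action on $\overline V$.

Take sections fixed by open subgroups of finite index. By Lemma \ref{lem:const},
\[\V(\pi)^{\oplus\dim\overline V}\cong\overline V\otimes_\F J_{\chi_x}(\pi)_*\]
as representations of $\gal$, with trivial action on the last factor. Since $\chi_x$ is generic and $(\M/\m\M)^\vee$ is a finite sum of copies of $\pi$, that factor is nonzero by Theorem \ref{thm:A}.

Finally, a finite dimensional indecomposable representation has a local endomorphism ring. So it is a summand of a direct sum only if it is a summand of one of the terms. Hence $\V(\pi)$ and $\overline V$ have the same finite dimensional indecomposable summands.
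\end{proof}

\subsection{Odd orthogonal groups}

Let $\mathsf F\ne\mathbb Q$ be a totally real field. Let $\mathsf G$ be the restriction of scalars of the special orthogonal group of a quadratic space over $\mathsf F$ of dimension $2m+1$, of signature $(2m-1,2)$ at one real place and definite at the others. Its Shimura varieties are compact and of abelian type, with reflex field $\mathsf F$. Assume that $\mathsf G$ is unramified at $p>2m$. Call a characteristic zero point of $\T$ \emph{classical} if it occurs in cohomology with algebraic coefficients.

\begin{prop}\label{prop:SO}
Assume \eqref{eq:conc}. Let $\rho:\mathrm{Gal}(\overline{\mathsf F}/\mathsf F)\to\mathrm{GSp}_{2m}(\T)$ be a continuous, finitely ramified representation with constant multiplier, whose traces topologically generate $\T$. Assume that $\overline\rho$ is absolutely irreducible over $\mathsf F(\zeta_p)$, and that for each classical point $z$:
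\begin{enumerate}
\item[(a)] $\rho_z$ is, up to a fixed Tate twist, the Galois representation of a cuspidal transfer of $z$ to $\mathrm{GL}_{2m}$, compatible with infinitesimal characters;
\item[(b)] the $z$-eigenspace in middle cohomology is a sum of copies of $\rho_z$.
\end{enumerate}
Then $\widetilde H[\m]\cong\overline\rho\otimes\pi$, and Theorem \ref{thm:B} applies at every place of $\mathsf F$ above $p$, with $\overline V=\overline\rho|_{\gal}$.
\end{prop}

\begin{proof}
The ring $\T$ is a quotient of a deformation ring, so it is Noetherian. By (A1), classical eigenvectors span a dense subspace of completed cohomology, and classical points are Zariski dense in $\mathrm{Spec}\,\T$. By (b), the kernel of the surjection $\T[\mathrm{Gal}(\overline{\mathsf F}/\mathsf F)]\to\mathrm M_{2m}(\T)$ kills completed cohomology. Morita equivalence gives the factorization.

By (a) and density, the centre of $U(\g_E)$ acts through the Sen polynomials of $\rho$, as in \cite{DPS}. This gives (A2).

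As $p>2m$, the representation $\rho_z$ remains irreducible over $\mathsf F(\zeta_{p^\infty})$. For a polarized cuspidal regular algebraic representation, this implies the vanishing of the adjoint Bloch--Kato Selmer group (\cite{Tho}). By global duality and purity, as in \cite{All}, the symplectic deformation space is then smooth at $\rho_z$ of dimension $[\mathsf F:\mathbb Q]\,m(m+1)=\dim B$. Every component of $\mathrm{Spec}\,\T$ contains a classical point, so (A3) follows.
\end{proof}

Assumptions (a) and (b) concern only classical automorphic forms. They are the statements provided by the endoscopic classification and by semisimplicity theorems for the cohomology; see the introduction of \cite{DvHKZ} and \cite{Lee} for their status. We do not reprove them here.

\end{document}
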